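\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{maincor}[thm]{Corollary}
\newtheorem*{known}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Cx}{\mathbb C^{\times}}
\newcommand{\tS}{\widetilde S}
\newcommand{\tX}{\widetilde X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fii}{\mathfrak i}
\newcommand{\irr}{\mathrm{irr}}
\newcommand{\git}{/\!\!/}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
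\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title{Nonabelian $(p,p)$ cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the theorem of Katzarkov and Pantev on nonabelian $(p,p)$ classes from points to subvarieties of any dimension, and we replace monodromy invariance by a necessary and sufficient condition. In a smooth projective family over a quasi-projective base, a subvariety of the character variety is stable under the $\Cx$-action of every fiber if and only if all its monodromy translates are stable under the $\Cx$-action of one fiber.
\end{abstract}

\tableofcontents

\section{Introduction}

We prove a theorem of the fixed part for subvarieties of nonabelian cohomology. For a monodromy invariant point and a projective base it is the theorem of Katzarkov and Pantev \cite{KP}. We first describe the linear model and the earlier nonabelian results.

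\subsection{Abelian $(p,p)$ classes and Hodge substructures}

The following result is due to Griffiths for a projective base, and to Deligne and Schmid in general.

\begin{known}[\cite{Gr,De1,Sc}]
A global flat section of a polarized variation of Hodge structure on a smooth connected quasi-projective variety has type $(p,p)$ everywhere if it has this type at one point.
\end{known}

Applied to orthogonal projectors, this also controls subspaces. A sub local system which is a Hodge substructure at one point is a subvariation.

In nonabelian Hodge theory the cohomology of a smooth projective variety $Y$ is the character variety $M_B(Y,G)$ of a complex reductive group $G$. It is homeomorphic to the moduli space of Higgs bundles, so rescaling the Higgs field gives a continuous action of $\Cx$ on it. The fixed points are the local systems underlying polarized complex variations of Hodge structure ($\C$VHS) \cite{S1,S2}. They are the nonabelian $(p,p)$ classes.

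\begin{known}[\cite{KP}]
Let $f:X\to S$ be smooth and projective with connected fibers, and let $S$ be smooth, connected and projective. Consider an algebraic section of the relative de Rham moduli stack, horizontal for the nonabelian Gauss--Manin connection. If one of its values underlies a $\C$VHS, then all of them do.
\end{known}

Jost and Zuo \cite{JZ} treat quasi-projective bases. Esnault and Kerz \cite{EK} allow non-proper fibers. They show, under a mild topological hypothesis, that an integral variation on a fiber extends to the nearby fibers exactly when its monodromy orbit is finite. Local criteria for a variation to persist are given in \cite{HSYZ}. These results concern a single local system. The global ones are proved by extending it to the total space of the family.

The counterpart of a Hodge substructure is a $\Cx$-stable subvariety of $M_B(Y,G)$. Examples are the local systems with monodromy in a given reductive subgroup, and those pulled back along a given morphism. With an added integrality condition, such subvarieties are the \emph{non-abelian Hodge cycles} of Lam \cite{La}. The Hodge substacks of \cite{BBT} are a related notion. The statement for subvarieties does not follow formally from the one for points. There are no projectors, and a subvariety need not contain any point with finite orbit.

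\subsection{Statement of the main theorem}

Let $f:X\to S$ be a smooth projective morphism with connected fibers, where $S$ is smooth, connected and quasi-projective. Fix $o\in S$ and a point above it, also called $o$, in the universal cover $\tS$. The group $\Gamma=\pi_1(S,o)$ acts on $\tS$ and on $M=M_B(X_o,G)$. Parallel transport identifies $M$ with $M_B(X_s,G)$ for $s\in\tS$, so each $s$ defines an action of $\Cx$ on $M$.

A \emph{subvariety} will mean a closed complex analytic subset. We say that a subvariety $Z\subset M$ is \emph{Hodge at $s$} if it is stable under the action defined by $s$. Note that $Z$ is Hodge at $s$ if and only if $\gamma Z$ is Hodge at $\gamma s$.

\begin{thm}\label{main}
Let $G$ be a complex reductive group and $Z\subset M_B(X_o,G)$ a subvariety. The following are equivalent.
\begin{enumerate}
\item[(1)] Every monodromy translate $\gamma Z$, $\gamma\in\Gamma$, is Hodge at $o$.
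\item[(2)] $Z$ is Hodge at every point of $\tS$.
\end{enumerate}
\end{thm}

Condition (1) says that $Z$ is Hodge at the points of $\Gamma o$, so the content is (1)$\Rightarrow$(2). No assumption is made on the dimension or the singularities of $Z$, or on the size of its orbit.

\begin{maincor}\label{finite}
A subvariety with finite monodromy orbit is Hodge at every point of $\tS$ if it is Hodge at one point.
\end{maincor}

For a point $Z$ this is the theorem of \cite{KP,JZ}. We know of no earlier result of this kind in positive dimension. The case of a graph generalizes the fact that a flat homomorphism of variations preserves the Hodge decompositions if it does so at one point.

\begin{maincor}\label{maps}
Let $X/S$ and $X'/S$ be two families as above, and let $\Phi:M_B(X_o,G)\to M_B(X'_o,G')$ be holomorphic and $\Gamma$-equivariant. If $\Phi$ commutes with the $\Cx$-actions at $o$, then it commutes with them at every $s\in\tS$.
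\end{maincor}

\begin{rem}
(i) Condition (1) covers infinite orbits. The local systems whose determinant is a given unitary character satisfy it. If that character has infinite orbit, so does each of these local systems.

(ii) It is not enough that $Z$ be Hodge at $o$. The uniformizing local system of a curve of genus at least two ceases to be a $\C$VHS when the curve moves.

(iii) We do not treat non-proper fibers. Nor do we decide whether an integral Hodge cycle satisfying (2) must have finite orbit, as it does in dimension zero \cite{EK}.
\end{rem}

The rank one case shows the mechanism of the proof.

\begin{ex}
Let $f$ be a family of curves over a hyperbolic curve, so that $\tS$ is a disc. Let $Z\subset H^1(X_o,\Cx)$ be the subtorus attached to $W\subset H^1(X_o,\mathbb Q)$. It is Hodge at $s$ when $W$ is a Hodge substructure. Assume (1) and use a symplectic basis adapted to $W\oplus W^\perp$. The off-diagonal block of the Cayley transform of the period matrix is a bounded holomorphic function which vanishes on $\Gamma o$. Since $S$ has finite area, $\Gamma o$ violates the Blaschke condition. Hence the block is zero.
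\end{ex}

In general we find a point $\rho\in Z$ which is a $\C$VHS on all fibers, and replace $W$ by the ideal of $Z$ in the jets of functions at $\rho$. The jets carry a varying Hodge filtration. The periods are no longer bounded, but they grow slowly on average. A Jensen type argument then shows that the Hodge numbers of the ideal are constant, and twistor theory turns this into the $\Cx$-stability of $Z$. Two difficulties arise: $\rho$ may be a singular point of $M$ and of $Z$, and the orbit of $\rho$ may approach more singular points.

Section~\ref{s:pre} collects background. Section~\ref{s:loc} studies Hodge subvarieties near a $(p,p)$ class and deals with the first difficulty. Section~\ref{s:GM} studies the Gauss--Manin connection on jets and deals with the second. Section~\ref{s:main} proves the theorem, first for curves and then in general. A lemma in invariant theory is left to the Appendix.

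\subsection{Notation and terminology}

Until Section~\ref{s:red}, $f$ is a family of curves of genus at least two over a hyperbolic curve $S$, and $G$ is a product of general linear groups. We identify $\tS$ with the unit disc, with coordinate $s$ and $o=0$. We write $\dist$ for its hyperbolic distance and put $\tX=X\times_S\tS$. The fibers carry their hyperbolic metrics. The letter $C$ denotes constants independent of $s$.

A point of $M$ is a semisimple flat bundle $(V,D)$ with one summand for each factor of $G$. We write $\fg$ for the sum of the endomorphism bundles of these summands, and $M^{\irr}$ for the smooth open set where they are all irreducible. The antiholomorphic involution $V\mapsto\overline V^{\vee}$ of $M$ is denoted by $\sigma$.

\section{Preliminaries on nonabelian Hodge structures}\label{s:pre}

\subsection{Twistors and the Hodge filtration}

Let $a=[V,D]\in M$. A harmonic metric on $X_s$ gives $D=\partial+\db+\theta+\theta^*$, where $\partial+\db$ is unitary. Put
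\begin{gather*}
D'=\partial+\theta^*,\qquad D''=\db+\theta,\qquad
D_\lambda=\partial+\db+\lambda^{-1}\theta+\lambda\theta^*,\\
a_s(\lambda)=[V,D_\lambda]\in M,\qquad E_s(a)=i\int_{X_s}\tr(\theta\wedge\theta^*).
\end{gather*}
For $|\lambda|=1$ the map $a\mapsto a_s(\lambda)$ is the action of $\lambda^{-1}$. For every $s$ we have $a_s(1)=a$ and $a_s(-1)=\sigma a$. We use the following facts.

\medskip\noindent\textbf{(H1)} \cite{Hi,S2,S3} For each $s$ the manifold $M^{\irr}$ is hyperk\"ahler, with Dolbeault complex structure $I$ and Betti complex structure $J$. The $\Cx$-action is $I$-holomorphic. The circle acts by isometries, rotates $J$ into $K=IJ$, and acts with weight one on the $I$-holomorphic symplectic form. The energy $E_s$ is proper on $M$. Up to a constant it is the moment map of the circle, and its gradient flow is the action of $\mathbb R_{>0}$. On irreducible local systems the harmonic metric, suitably scaled, depends real analytically on $(s,a)$.

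\medskip\noindent\textbf{(H2)} \cite[\S\S4, 8]{S3} Let $\cM\to\tS\times\C$ be the relative moduli space of semistable $\lambda$-connections of degree zero, with its $\Cx$-action. Over $\lambda\ne0$ it is $M\times\tS\times\Cx$, and $\Cx$ acts on the last factor. The vector field $\lambda\partial_s$ of this product extends to a holomorphic derivation $\Xi$ of $\cO_\cM$. This is Griffiths transversality.

\medskip\noindent\textbf{(H3)} \cite[\S4]{S3} The holomorphic sections $\ell_{a,s}(\lambda)=[D''+\lambda D']$ define a homeomorphism $M\times\C\to\cM_s$, which is real analytic on $M^{\irr}\times\C$. For $\lambda\neq0$ we have $\ell_{a,s}(\lambda)=(a_s(\lambda),s,\lambda)$. Glue $\cM_s$ to its conjugate by $(b,\lambda)\mapsto(\sigma b,-1/\bar\lambda)$. On the irreducible locus this gives the twistor space of $M^{\irr}$, and the $\ell_{a,s}$ are its real twistor lines.

\medskip\noindent\textbf{(H4)} \cite{GS,De2} The Higgs field of a $\C$VHS on the disc is bounded, in the Poincar\'e and Hodge metrics, by a constant depending only on the rank.

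\subsection{Hodge subvarieties}

The first lemma holds for every family and every reductive group. An inclusion of reductive groups induces a finite map of character varieties \cite{Vi}, compatible with all the $\Cx$-actions.

\begin{lem}\label{comp}
{\rm(a)} The irreducible components of a subvariety which is Hodge at $s$ are Hodge at $s$.

{\rm(b)} Let $\pi:M'\to M$ be finite and equivariant for the actions at $s$. An irreducible subvariety $Z'\subset M'$ is Hodge at $s$ if and only if $\pi(Z')$ is.
\end{lem}

\begin{proof}
Consider the points near which $Z$ is a topological manifold. They include the regular points. At each of them $Z$ is locally irreducible, since a closed set of codimension two does not disconnect a manifold. So the irreducible components are the closures of the connected components of this locus, and a connected group preserves each of them. Part (b) follows because $Z'$ is a component of $\pi^{-1}\pi(Z')$.
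\end{proof}

Every point of $M$ is a sum of irreducible local systems. Hence every irreducible $Z$ is the image of an irreducible subvariety $Z'$ of the character variety $M'$ of a Levi subgroup, with $Z'$ meeting $M'^{\,\irr}$. We call $Z'$ a \emph{Levi lift} of $Z$.

Recall also that a complex analytic set is a smooth submanifold only near its regular points \cite[\S2]{Mi}. So diffeomorphisms which preserve it preserve its singular locus.

\begin{lem}\label{tw}
Let $Z$ be irreducible of dimension $d$, meeting $M^{\irr}$, and stable under $U(1)$ at $s$. Then $Z^\circ=Z^{\rm reg}\cap M^{\irr}$ is a hyperk\"ahler submanifold. The set
\[
\cZ=\{\ell_{a,s}(\lambda):a\in Z,\ \lambda\in\C\}\subset\cM_s
\]
is analytic of pure dimension $d+1$ and $\Cx$-stable, and it equals $Z\times\Cx$ over $\lambda\ne0$. In particular $Z$ is Hodge at $s$.
\end{lem}

\begin{proof}
The circle preserves $Z^\circ$. So its tangent spaces are stable under $J$ and $K$, and the part of $\cZ$ coming from $Z^\circ$ is a complex submanifold of dimension $d+1$. It is open and dense in the closed set $\cZ$.

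The rest of $\cZ$ is covered by countably many smooth images of manifolds of real dimension at most $2d$. To see this, stratify $Z\setminus Z^\circ$, pass to Levi lifts, and use that the $\ell_{a,s}$ commute with direct sums. Shiffman's theorem \cite{Sh} says that the closure of a pure $p$-dimensional analytic set is analytic across a closed set of zero $(2p-1)$-dimensional Hausdorff measure. Hence $\cZ$ is analytic.

Finally $t\cdot\ell_{a,s}(\lambda)=\ell_{t\cdot a,s}(t\lambda)$ for $|t|=1$. So $\cZ$ is stable under $U(1)$, hence under $\Cx$. Its fibers at $\lambda=1$ and $\lambda=0$ are the Betti and Dolbeault forms of $Z$.
\end{proof}

\section{The local structure at a $(p,p)$ class}\label{s:loc}

\subsection{Kuranishi coordinates}\label{s:kur}

Fix $s$ and a $\C$VHS $V=\bigoplus V^p$ on $X_s$, with Hodge metric $h$ and class $\rho\in M$. We assume that $V$ is \emph{normalized}: it is an orthogonal sum of irreducible variations, each with lowest Hodge index $0$. Its group $A$ of flat automorphisms is then a product of general linear groups, and commutes with the grading, $D'$ and $D''$. Let $\fa$ be the Lie algebra of $A$.

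A form of type $(k,l)$ with values in $\fg^p$ has \emph{Hodge degree} $p+k$, and $w_t$ multiplies it by $t^{p+k}$. The operator $D''$ preserves this degree and $D'$ raises it by one. By the K\"ahler identities \cite[\S2]{S1}, the Laplacians of $D$, $D'$, $D''$ and $D^c=D''-D'$ are proportional. On sections, $D''D'$ is a constant multiple of the Laplacian times the K\"ahler form.

Let $H=H^1(X_s,\fg)$, represented by harmonic forms. Let $q(\xi)\in H^2(X_s,\fg)$ be the class of $\frac12[\xi,\xi]$, and put
\[
Q=q^{-1}(0),\qquad P=\C[Q]^A=\bigoplus_{j\ge0}P_j.
\]
We call $j$ the \emph{order}. A function $\varphi\in P$ has Hodge degree $p$ if $\varphi\circ w_t^{-1}=t^p\varphi$. This makes $P_j$ a Hodge structure of weight $-j$.

We need the explicit form of the construction of Goldman and Millson \cite{GM}; see also \cite{ES}. For $\xi\in H$ there is a unique series $\alpha(\xi)=\xi+\alpha_2(\xi)+\cdots$, with $D'$-exact higher terms, such that
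\[
D''\alpha+\tfrac12[\alpha,\alpha]=q(\xi).
\]
Indeed, all the brackets except $[\xi,\xi]$ are $D'$-exact, so one solves order by order by inverting $D''D'$. The series converges for small $\xi$ and commutes with $A$ and $w_t$. For $\xi\in Q$ the operator $D''+\lambda D'+\alpha(\xi)$ is an integrable $\lambda$-connection.

Conversely, let $D''+\lambda D'+\beta$ be an integrable formal deformation. There is a unique gauge transformation $e^\zeta$ with $\zeta\perp\fa$ which makes $\beta$ $D'$-closed. It is found order by order by inverting $D'(D''+\lambda D')=D'D''$, so its coefficients are polynomial in $\lambda$. The new $\beta$ equals $\alpha(\xi)$, where $\xi\in Q$ is its harmonic part. We call $\xi$ the \emph{Kuranishi coordinate} of the deformation.

\medskip\noindent\textbf{(H5)} \cite[\S10]{S2}, \cite[\S9]{S3} The resulting map $(Q\git A)\times\C\to\cM_s$ is a local isomorphism along $0\times\C$. It is equivariant for the action $(\xi,\lambda)\mapsto(w_t\xi,t\lambda)$.

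\medskip
At $\lambda=1$ we obtain a chart $\kappa_s$ and an isomorphism $\kappa_s^*:\widehat\cO_{M,\rho}\to\widehat P$.

The same recursion with $D^c$ in place of $D'$ gives a series $\alpha^c(\xi)$, which describes the $D^c$-closed deformations of $D$. For $\xi\in Q$ the form $\beta=\alpha^c(\xi)$ satisfies $D'\beta=D''\beta=-\frac14[\beta,\beta]$. Hence
\begin{equation}\label{line}
D''+\lambda D'+\tfrac{1+\lambda}{2}\,\beta
\end{equation}
is integrable for all $\lambda$. Let $\psi_\lambda(\xi)=\frac{1+\lambda}2\xi+\cdots$ be its Kuranishi coordinate. The coefficients of $\psi_\lambda$ are polynomial in $\lambda$. For $\lambda\ne0,-1$ put
\[
T_\lambda=w_\lambda^{-1}\circ\psi_\lambda\circ\psi_1^{-1}.
\]
This is an $A$-equivariant formal automorphism of $Q$. It takes the coordinate of $D+\beta$ to that of the flat connection attached to \eqref{line}. Its pullback $T_\lambda^*$ multiplies a leading term of order $j$ and Hodge degree $p$ by $(\frac{1+\lambda}2)^j\lambda^p$.

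\subsection{Homogeneity of Hodge subvarieties}

Verbitsky \cite{Ve} proves that hyperk\"ahler varieties have homogeneous singularities by complexifying and setting the antiholomorphic variables to zero. We use this idea along arcs, since harmonic metrics need not vary analytically near a reducible $\rho$.

\begin{prop}\label{hom}
If $Z\ni\rho$ is Hodge at $s$, then the ideal of $Z$ in $\widehat P$ is stable under every $T_\lambda^*$.
\end{prop}

\begin{proof}
A formal function which vanishes on all holomorphic arcs in $Z$ through $\rho$ lies in the ideal of $Z$, by formal curve selection and Artin approximation. So it suffices to show that $T_\lambda$ maps such arcs into $Z$. After a ramified base change an arc lifts to $\xi(t)\in Q$ with $\xi(0)=0$.

\emph{Step 1: harmonic metrics along the arc.} For small $\xi\in H$ and a metric $h'$, let $\mathcal E(\xi,h')$ be the squared $L^2$ norm of the $h'$-Hermitian part of the connection $D+\alpha(\xi)$. Harmonic metrics are the critical points of $\mathcal E(\xi,\cdot)$.

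Write $h'=he^\zeta$. The Hessian in $\zeta$ at $(0,h)$ is a positive multiple of $\|D\zeta\|^2$. By the implicit function theorem there is a unique small critical point $\zeta(\xi)$ among the Hermitian $\zeta\perp\fa$, and it is real analytic in $\xi$. Put $k(\xi)=\mathcal E(\xi,he^{\zeta(\xi)})$. This function is invariant under the unitary subgroup of $A$.

Harmonic forms solve the linearized equation, so $\zeta(\xi)=O(|\xi|^2)$ and $k(\xi)=\mathcal E(\xi,h)+O(|\xi|^3)$. Hence the Levi form of $k$ at $0$ is a positive multiple of $\|\xi\|^2$. If $\xi$ is critical for $k$ on its $A$-orbit, then $he^{\zeta(\xi)}$ is harmonic, because the variations of $\zeta$ and those induced by $A$ span all variations of the metric.

Now apply Lemma~\ref{arc}. After base change, and after replacing $\xi(t)$ by an arc in $Q$ with the same image in $Q\git A$, the connection $D+\alpha(\xi(t))$ has a harmonic metric $h(g\,\cdot,\cdot)$ with $g=g(t,\bar t)$ real analytic. Translating the arc by an element of $A$, we may assume that $g(0,0)=1$.

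\emph{Step 2: complexification.} Put $\nabla_+=D+\alpha(\xi(t))$. Its dual connection for the harmonic metric is $\nabla_-=g^{-1}\bigl(D_{-1}-\alpha(\xi(t))^*\bigr)g$. The family $D_\lambda$ of this harmonic bundle is
\[
\nabla_-+\tfrac{1+\lambda^{-1}}2(\nabla_+-\nabla_-)^{1,0}+\tfrac{1+\lambda}2(\nabla_+-\nabla_-)^{0,1}.
\]
It is flat, and its class lies in $Z$ for $|\lambda|=1$. Both properties are analytic identities, since $Z$ is defined by global holomorphic functions. So they persist for all $\lambda\in\Cx$ and for independent values of $t$ and $\bar t$.

Set $\bar t=0$ and conjugate by $g(t,0)$. Then $\nabla_-$ becomes the constant connection $D_{-1}$, and $\nabla_+$ becomes $D+\beta(t)$ with $\beta(0)=0$. The family becomes the family of flat connections attached to \eqref{line}. Its flatness for all $\lambda$ forces $D^c\beta=0$. So this family is the image of our arc under $T_\lambda$, and it lies in $Z$.
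\end{proof}

\section{The Gauss--Manin connection on jets}\label{s:GM}

In this section $V$ is a normalized $\C$VHS on $\tX$, with class $\rho$. The subvariety $Z$ contains $\rho$ and is Hodge at every point of $\Gamma o$.

\subsection{The variation of jets}

The spaces $H$ form a polarized variation of weight one on $\tS$, whose Hodge metric is the $L^2$ metric \cite{Zu}. The map $q$ and the elements of $A$ are morphisms of variations. So the $P_j$ are polarized variations, as subquotients of $\operatorname{Sym}^jH^\vee$.

Fix $N$ and put $R=\cO_{M,\rho}/\mathfrak m^N$. Each $s$ gives an isomorphism
\[
\kappa_s^*:R\longrightarrow P/P_+^N,\qquad P_+=\bigoplus_{j>0}P_j.
\]
Through it $R$ acquires a Hodge norm $\|\cdot\|_s$, a filtration $W^j$ by order $\ge j$, and a filtration $F_s^p$ by Hodge degree $\ge p$.

Taking the Kuranishi coordinate on $X_s$ of the deformation constructed on $X_{s'}$ gives $\kappa_{s'}=\kappa_s\circ\chi_{s,s'}$, where $\chi_{s,s'}$ is tangent to the identity. Hence $W$ and leading terms do not depend on $s$, and $(\gr_WR,F)$ is a direct sum of polarized variations.

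Let $\mathfrak p\subset\cO_\cM$ be the ideal of the holomorphic section $(s,\lambda)\mapsto\ell_{\rho,s}(\lambda)$. Regard $\cR=\cO_\cM/\mathfrak p^N$ as a coherent sheaf on $\tS\times\C$. Over $\lambda\neq0$ it is $R\otimes\cO$.

\begin{lem}\label{trans}
The $F^p$ are holomorphic subbundles of $R\otimes\cO_{\tS}$, and $\partial_sF^p\subset F^{p-1}$. The sections of $\cR$ which are homogeneous of degree $-p$ are the $\lambda^{-p}\varphi(s)$, where $\varphi$ is a holomorphic section of $F^p$.
\end{lem}

\begin{proof}
By (H5) the restriction of $\cR$ to $\{s\}\times\C$ is $(P/P_+^N)\otimes\cO$, equivariantly. So $\cR$ has constant rank and is an equivariant vector bundle. Locally in $s$ it has a frame of homogeneous sections, and by (H5) it is the Rees bundle of $F$. The derivation $\Xi$ preserves $\mathfrak p$, since it does so for $\lambda\ne0$. It acts on $\cR$ as $\lambda\partial_s$, which gives the transversality.
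\end{proof}

Let $\fii\subset R$ be the image of the ideal of $Z$, let $r=\dim\fii$, and choose a generator $v$ of $\bigwedge^r\fii\subset\bigwedge^rR$. All the above structures pass to $\bigwedge^rR$. Write
\[
\kappa_s^*v=v_j+v_{j+1}+\cdots
\]
according to order. The leading term $v_j\ne0$ is a flat section of a polarized variation of weight $-j$. Put $p_0=-j/2$.

\begin{lem}\label{pure}
For $s\in\Gamma o$ the vector $v_j$ has pure Hodge degree $p_0$, and $v\in F_s^{p_0}\setminus F_s^{p_0+1}$. The norm $\|v_j\|_s$ is the same for all $s\in\Gamma o$.
\end{lem}

\begin{proof}
By Proposition~\ref{hom}, $\kappa_s^*v$ is an eigenvector of every $T_\lambda^*$. Its leading term therefore has a pure Hodge degree $p$, and the eigenvalue is $(\frac{1+\lambda}2)^j\lambda^p$.

The involution $\sigma$ preserves $Z$. On leading terms it induces the conjugation of $H$ given by minus the adjoint for the flat polarization, which exchanges the degrees $k$ and $1-k$. So the line $\C v_j$ is real, and $p=-j-p$. For a vector of pure type the Hodge norm is computed by the flat polarization. This proves the assertions about $v_j$.

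Let $v^{k}$ be the component of $\kappa_s^*v$ of Hodge degree $k$. The eigenvector equation reads
\[
\sum_k\lambda^kv^k=\bigl(\tfrac{1+\lambda}2\bigr)^j\lambda^{p_0}\,(\psi_1\psi_\lambda^{-1})^*\kappa_s^*v .
\]
Since $\psi_\lambda$ is regular and invertible at $\lambda=0$, we get $v^k=0$ for $k<p_0$. Also $v^{p_0}\neq0$, because $v_j\neq0$.
\end{proof}

\subsection{Growth estimates}

Let $e_1(s)\le e_2(s)\le\cdots$ be the positive eigenvalues of $D^*D$ on sections of $\fg$ over $X_s$. By the Hodge and Lefschetz decompositions, the Laplacians on forms have the same positive spectrum, up to multiplicity. Put
\[
\Lambda(s)=\max\{2,\ 1/e_1(s),\ 1/\inj(X_s)\},
\]
where $\inj$ is the injectivity radius.

We measure H\"older norms on unit discs in the universal cover of $X_s$. By (H4) and elliptic regularity, the Hodge metric has uniformly bounded derivatives on such a disc, in a flat frame orthonormal at the center. So the Schauder estimates hold there with uniform constants.

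\begin{lem}\label{geom}
If $\dist(s,s')\le1$, there is a diffeomorphism $X_s\to X_{s'}$, compatible with the markings, under which the hyperbolic metrics and the Hodge metrics of $V$ are uniformly equivalent. It and its inverse have uniformly bounded derivatives. In particular $e_i(s')/e_i(s)$ and $\Lambda(s')/\Lambda(s)$ are uniformly bounded above and below.
\end{lem}

\begin{proof}
Map $\tS$ to Teichm\"uller space, and use the Bers embedding centered at $X_s$. Its image has norm at most $6$. By the Schwarz lemma, a disc $\Delta$ about $s$ of fixed hyperbolic radius maps into the unit ball.

On that ball the Ahlfors--Weill section \cite{AW} gives harmonic Beltrami differentials of norm at most $1/2$, depending holomorphically on $s'$. They have uniformly bounded derivatives. They trivialize the family over $\Delta$ in such a way that the discs $\Delta\times\{x\}$ are holomorphic. Applying (H4) to these discs compares the Hodge metrics over the concentric disc of half the radius. A bounded number of such steps covers distance one. The assertion on eigenvalues follows from the min-max principle.
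\end{proof}

\begin{lem}\label{growth}
For all $s\in\tS$ we have $\log\|v\|_s\le C\bigl(\log\Lambda(s)+\dist(s,\Gamma o)\bigr)$.
\end{lem}

\begin{proof}
The Green operators on $X_s$ have $L^2$ norm at most $\Lambda(s)$. The area of $X_s$ is constant, and a unit disc covers $X_s$ at most $C\Lambda(s)^2$ times. By the Schauder estimates, the Green operators (gaining two derivatives) and the harmonic projections are bounded by $\Lambda(s)^C$ between H\"older spaces.

The recursions of Section~\ref{s:kur} involve only these operators, brackets, $D'$ and $D''$, and they lose no derivatives. They make sense for all $\xi\in H$. Hence each Taylor coefficient of $T_3$ is bounded by a fixed power of $\Lambda(s)$. By Lemma~\ref{geom} the same holds for $\chi_{s,s'}$ when $\dist(s,s')\le1$.

Suppose first that $s\in\Gamma o$. The operator $T_3^*$ is block triangular for the order. Its diagonal blocks act on the orthogonal Hodge components by the numbers $2^i3^p$, which are pairwise distinct. Solving the eigenvector equation successively for $v_{j+1},v_{j+2},\dots$ gives $\|v\|_s\le\Lambda(s)^C\|v_j\|_s$. By Lemma~\ref{pure} this is the required bound.

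For general $s$, join it to $\Gamma o$ by $n\le1+\dist(s,\Gamma o)$ steps of length at most one. Along the way $\Lambda\le\Lambda':=C^n\Lambda(s)$. Each transition operator is block triangular. Its diagonal blocks have norm at most $C$, by Lemma~\ref{geom}, and its other blocks have norm at most $\Lambda'^{\,C}$. The number of blocks is fixed, so the product has norm at most $C^n(n\Lambda')^C$.
\end{proof}

\subsection{Small eigenvalues}

The function $\Lambda$ can be unbounded on $\Gamma o$, because the orbit of $\rho$ can approach local systems with more automorphisms. We show that this happens slowly.

Let $\cB\varphi(s)$ be the average of $\varphi$ over the hyperbolic unit disc centered at $s$. Define probability measures $\nu_n$ on $\tS$ by $\int\varphi\,d\nu_n=\frac1n\sum_{k=1}^n\cB^k\varphi(o)$. Then
\begin{equation}\label{tele}
\int(\cB\varphi-\varphi)\,d\nu_n=\tfrac1n\bigl(\cB^{n+1}\varphi(o)-\cB\varphi(o)\bigr).
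\end{equation}
The operator $\cB$ descends to a symmetric Markov operator on the connected finite area surface $S$. So the measures $\varphi\mapsto\cB^k\varphi(o)$, $k\ge1$, project to measures on $S$ with uniformly bounded densities. By the mean ergodic theorem the projections of the $\nu_n$ converge to the normalized area measure. Since $\dist(\cdot,\Gamma o)$ is integrable on $S$, we also have
\begin{equation}\label{cusp}
\cB^n\bigl(\dist(\cdot,\Gamma o)\bigr)(o)\le C.
\end{equation}

\begin{lem}\label{drift}
$\liminf_{n\to\infty}\frac1n\,\cB^n(\log\Lambda)(o)=0$.
\end{lem}

\begin{proof}
By Lemma~\ref{geom}, $\log(1/\inj X_s)\le C(1+\dist(s,\Gamma o))$. In view of \eqref{cusp}, only $e_1$ needs attention. Let $m$ be the rank of $\fg$. For $0<\varepsilon<1$ put
\[
L_\varepsilon=\sum_{i=1}^m\log\min(e_i,\varepsilon).
\]
Then $\log^+(1/e_1)\le-L_\varepsilon$. Moreover $|\cB L_\varepsilon-L_\varepsilon|\le C$, with $C$ independent of $\varepsilon$.

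\smallskip
\emph{Claim.} Let $S_0\subset S$ be compact and $\delta,\varepsilon_0>0$. For small $\varepsilon$ we have $\cB L_\varepsilon(s)\ge L_\varepsilon(s)-\delta$ whenever $s$ lies over $S_0$ and none of $e_1(s),\dots,e_m(s)$ lies in $[\varepsilon^2,\varepsilon_0]$.

\smallskip
Suppose that $(\varepsilon_k,s_k)$ are counterexamples with $\varepsilon_k\to0$. Replace $V$ by suitable $\Gamma$-translates $V_k$, so that $s_k$ converges in $\tS$. By (H4), as in \cite{De2}, a subsequence of the period maps and monodromies converges after conjugation. Thus $V_k$ converges, smoothly on compact subsets of $\tX$, to a $\C$VHS $V_\infty$.

We may assume that exactly $l$ of the $m$ eigenvalues at $s_k$ are smaller than $\varepsilon_k^2$. Their eigensections and the identity give at least $l+1$ independent flat sections of $\fg_\infty$. So $l<m$ and $e_{l+1}(s_k)>\varepsilon_0$. By Lemma~\ref{geom} the gap persists for $\dist(s',s_k)\le1$, and for large $k$
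\[
L_{\varepsilon_k}(s')-L_{\varepsilon_k}(s_k)=\log\prod_{i\le l}\frac{e_i(s')}{e_i(s_k)}.
\]

Trivialize the family smoothly. Let $\Pi=\Pi_{k,s'}$ be the spectral projection onto the eigenvalues below the gap. It commutes with $D$, and it converges, uniformly in $s'$, to the harmonic projection for $V_\infty$. Let $\phi_1,\dots,\phi_l$ be orthonormal eigensections at $s_k$ for $e_1,\dots,e_l$. The closed forms $\xi_i=D\phi_i/\sqrt{e_i(s_k)}$ are orthonormal eigenforms at $s_k$. After passing to a subsequence, they converge to orthonormal harmonic forms $\xi_i^\infty$, and the $\phi_i$ converge to flat sections.

Let $z$ be the wedge product of an orthonormal basis of flat sections of $\fg_k$ at $s_k$. Computing the determinant of $D^*D$ on the image of $\Pi$ modulo the flat sections gives
\[
\prod_{i\le l}\frac{e_i(s')}{e_i(s_k)}
=\frac{\|\Pi\xi_1\wedge\dots\wedge\Pi\xi_l\|^2_{s'}\;\|z\|_{s'}^2}
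{\|z\wedge\Pi\phi_1\wedge\dots\wedge\Pi\phi_l\|^2_{s'}}.
\]
The determinant of a polarized variation has a flat Hodge metric. Applied to $H^0(\fg_k)$ and $H^0(\fg_\infty)$, this shows that $\|z\|_{s'}=1$ and that the denominator tends to $1$. So the product converges uniformly to the squared Hodge norm of the flat section $[\xi_1^\infty]\wedge\dots\wedge[\xi_l^\infty]$ of $\bigwedge^lH^1(\fg_\infty)$. The logarithm of the Hodge norm of a flat section is subharmonic. This contradicts the choice of $s_k$ and proves the claim.

Now pass to a subsequence along which the images of the $\nu_n$ under $(e_1,\dots,e_m)$ converge to a measure $\nu$ on $[0,\infty]^m$. Given $\delta$, choose $\varepsilon_0$ so that $\nu\{0<e_i\le\varepsilon_0\text{ for some }i\}<\delta$. Choose $S_0$ so that the points not over $S_0$ have $\nu_n$-measure less than $\delta$. Take $\varepsilon$ as in the claim.

For large $n$ in the subsequence, the hypotheses of the claim fail on a set of $\nu_n$-measure at most $2\delta$. By \eqref{tele} we get $\frac1n\cB^{n+1}L_\varepsilon(o)\ge-C\delta-o(1)$. The subsequence does not depend on $\delta$, so the lemma follows.
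\end{proof}

\subsection{Constancy of the Hodge numbers}

The next argument uses the curvature computation from the classical theorem of the fixed part \cite[\S7]{Gr}, \cite[\S7]{Sc}. In a polarized variation, a holomorphic section of $\gr_F^p$ killed by the Higgs field has subharmonic log-norm.

\begin{prop}\label{const}
For every $N$ and $p$, the dimension of $F_s^p\cap\fii$ is constant for $s$ near $o$.
\end{prop}

\begin{proof}
We first show that $v\in F_s^{p_0}$ for all $s$. Let $p$ be the largest integer such that $v\in F_s^p$ for all $s$, and suppose that $p<p_0$. Let $i$ be the largest integer such that the class of $v$ in $\gr^p_F$ lies in $W^i$ for all $s$.

The image $\bar v$ of this class in $\gr_F^p\gr_W^i$ is a holomorphic section which is not identically zero. Since $v$ is flat, Lemma~\ref{trans} shows that the Higgs field kills $\bar v$. Hence $u=\log\|\bar v\|$ is subharmonic. Also $u\le\log\|v\|_s$, so Lemmas~\ref{growth} and~\ref{drift}, together with \eqref{cusp}, give
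\[
\liminf\tfrac1n\,\cB^nu(o)\le0.
\]

On the other hand, $\bar v$ vanishes on $\Gamma o$ by Lemma~\ref{pure}. The Riesz measure of $u$ thus has mass at least one at each point of $\Gamma o$. By Jensen's formula $\cB u-u\ge0$ everywhere, and $\cB u-u\ge c>0$ within distance $1/2$ of $\Gamma o$. The $\nu_n$-measure of this neighborhood has a positive limit. By \eqref{tele}, $\liminf\frac1n\cB^nu(o)>0$. This is a contradiction.

Since $v\notin F_o^{p_0+1}$, the vector $v$ lies in $F_s^{p_0}\setminus F_s^{p_0+1}$ for all $s$ near $o$. This says that $\sum_pp\dim\gr^p_{F_s}\fii=p_0$. Up to a constant, the left side is a finite sum of the functions $\dim(F_s^p\cap\fii)$. They are upper semicontinuous, so each is constant near $o$.
\end{proof}

\section{The main theorem}\label{s:main}

\subsection{A warmup: finding a $(p,p)$ class}

The energy is plurisubharmonic by Toledo \cite{To}, and its reciprocal is plurisuperharmonic by Kim, Wan and Zhang \cite{KWZ}. Families of constant energy are studied in \cite{Ts}. We include a proof of the equivariant statement that we need.

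\begin{lem}\label{energy}
Let $a\in M^{\irr}$ satisfy $\sigma a=a$. Then $-1/(1+E_s(a))$ is subharmonic in $s$. If it is constant, and $a$ underlies a $\C$VHS on one fiber, then $a$ underlies a $\C$VHS on $\tX$.
\end{lem}

\begin{proof}
The determinant of each summand is unitary. Scale the fiberwise harmonic metrics so that they induce fixed flat metrics on these determinants. They then form a smooth metric over $\tX$. Decompose $D=\partial+\db+\theta+\theta^*$ on $\tX$, and put $\eta=\db\theta$.

Flatness gives $\partial\theta=0$, $\eta^*=-\eta$ and $\db^2=-\theta^*\wedge\theta^*$. Hence $\omega=i\tr(\theta\wedge\theta^*)$ satisfies the Siu--Sampson identities
\[
\partial\omega=i\tr(\theta\wedge\eta),\qquad
i\partial\db\omega=\tr(\eta\wedge\eta)-2\tr(\theta\wedge\theta\wedge\theta^*\wedge\theta^*).
\]
Since $\eta$ vanishes on the fibers, in local coordinates $(z,s)$ we have
\[
\eta=b\,dz\wedge d\bar s+b^*ds\wedge d\bar z+c\,ds\wedge d\bar s,\qquad c^*=c.
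\]
Integration along the fibers, with respect to $i\,dz\wedge d\bar z$, gives
\[
E=\int|\theta_z|^2,\quad
\partial_sE=-\int\tr(\theta_zb^*),\quad
\partial_s\partial_{\bar s}E=2\int\bigl(|b|^2+|[\theta_z,\theta_s]|^2\bigr).
\]
So $2|\partial_sE|^2\le E\,\partial_s\partial_{\bar s}E$, which proves the first assertion.

If $E$ is constant, then $b=0$ and $\theta\wedge\theta=0$. It follows that $\db\eta=0$ and $[\eta,\theta]=0$. These equations and their adjoints say that $c$ is flat along the fibers. So $c$ is scalar on each summand. It is also traceless there, hence zero. Thus every $D_\lambda$ is flat on $\tX$.

Take $t\in U(1)$ of infinite order. The Hodge decomposition on the given fiber yields a unitary isomorphism between $D$ and $D_t$ on that fiber. It extends to a flat isomorphism on $\tX$, because $\tS$ is contractible. The extension is unitary by uniqueness of the scaled harmonic metrics. It is therefore parallel for $\partial+\db$, and it conjugates $\theta$ to $t^{-1}\theta$. Its eigenbundles give a Hodge decomposition on $\tX$, as in \cite[Lemma~4.1]{S1}.
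\end{proof}

\begin{prop}\label{core}
A nonempty subvariety $Z$ which is Hodge on $\Gamma o$ contains the class of a normalized $\C$VHS on $\tX$.
\end{prop}

\begin{proof}
Among the nonempty irreducible subvarieties of $Z$ which are Hodge on $\Gamma o$, choose one of minimal dimension. Let $Z_1\subset M'$ be a Levi lift of it. The subvariety $Z_1\setminus M'^{\,\irr}$ is Hodge on $\Gamma o$ and has smaller dimension. By Lemma~\ref{comp} and minimality it is empty. For the same reason the singular locus of $Z_1$ is empty. So $Z_1$ is a closed submanifold, and it is hyperk\"ahler at each $s\in\Gamma o$.

The proper function $E_o$ has a minimum on $Z_1$, which is fixed by the circle. Let $\Sigma$ be the component through this point of the fixed locus in $Z_1$. The energy is constant on $\Sigma$, so $\Sigma$ is compact and consists of minima. The weights of the circle on $(TZ_1,I)$ along $\Sigma$ are therefore nonnegative. The symplectic form pairs the weights $k$ and $1-k$, so all weights are $0$ or $1$. Hence the fixed locus of $-1\in U(1)$ coincides with $\Sigma$ near $\Sigma$.

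Thus $\Sigma$ is a compact connected component of $Z_1^\sigma$, and this description does not involve $o$. For every $s\in\Gamma o$ it follows that $\Sigma$ is a K\"ahler submanifold stable under the circle of $s$. So $\max_\Sigma E_s$ is attained at a $\C$VHS on $X_s$. The energy of a $\C$VHS equals $2\pi\sum p\deg V^p$ by the Chern--Weil formula, and it is bounded by (H4). Hence these maxima take finitely many values.

Consider
\[
U(s)=\sup_{\gamma\in\Gamma,\ a\in\Sigma}\ \frac{-1}{1+E_{\gamma s}(a)}.
\]
A $K$-quasiconformal map changes energies by a factor at most $K$, so the functions in the supremum are locally equicontinuous. By Lemma~\ref{energy}, $U$ descends to a bounded continuous subharmonic function on the algebraic curve $S$. It is therefore constant.

At $s=o$ the supremum is attained by a pair $(\gamma,a)$ such that $a$ is a $\C$VHS on $X_{\gamma o}$. By the maximum principle $E_s(a)$ is constant in $s$. By Lemma~\ref{energy}, $a$ underlies a $\C$VHS on $\tX$. Shift the gradings of its irreducible summands to normalize it, and take its image in $Z$.
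\end{proof}

\subsection{Families of curves}

Let $Z$ be irreducible of dimension $d$, meeting $M^{\irr}$, and Hodge on $\Gamma o$. Choose $\rho\in Z$ by Proposition~\ref{core}, and let $\cZ\subset\cM_o$ be given by Lemma~\ref{tw}. We first extend the equations of $\cZ$ across $\lambda=0$, to every finite order in $s$.

Put $x=\ell_{\rho,o}(0)$ and $\cA=\cO_{\cM,x}$. Let $\cY$ be the union of those branches of $\cZ$ at $x$ which contain the germ of the line $\ell_{\rho,o}$. Near $\ell_{\rho,o}(\lambda)$, for small $\lambda\ne0$, it coincides with $Z\times\Cx$. Let $\cI\subset\cA$ be the ideal of $\cY$, and define ideals
\[
\cI_k=\{\varphi\in\cA:\ \Xi^i\varphi\in\cI\ \text{ for }0\le i\le k\}.
\]

\begin{lem}\label{extend}
For every $k$ we have $\cI=\cI_k+(s)$.
\end{lem}

\begin{proof}
The ideal $\cI$ is stable under $U(1)$, so it is generated by homogeneous elements. Let $\varphi\in\cI$ have degree $-p$, and fix $N$. By Lemma~\ref{trans} its class in $\cR|_{s=0}$ is $\lambda^{-p}\bar\varphi$, and $\bar\varphi\in F_o^p\cap\fii$. By Proposition~\ref{const}, $\bar\varphi$ extends to a holomorphic section $\bar\varphi(s)$ of $F^p\cap\fii$ near $o$. Lift the section $\lambda^{-p}\bar\varphi(s)$ of $\cR$ to $\varphi_N\in\cA$. Then
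\begin{equation}\label{approx}
\varphi-\varphi_N\in(s)+\mathfrak p^N.
\end{equation}

For $\lambda\ne0$ the class of $\Xi^i\varphi_N$ is $\lambda^{i-p}\partial_s^i\bar\varphi(s)$, which lies in $\fii$. Let $B=\cA/\cI$, and let $\mathfrak q\subset B$ be the prime ideal of the line. We have shown that the image of $\Xi^i\varphi_N$ in $B$ lies in the symbolic power $\mathfrak q^{(N)}$.

The ring $B$ is reduced, and its minimal primes lie in $\mathfrak q$. The same is true for $\widehat B$, since completions of analytic local domains are domains. So the symbolic powers of $\mathfrak q\widehat B$ have zero intersection. By Chevalley's lemma they tend to zero in the topology of the maximal ideal. Thus $\Xi^i\varphi_N\to0$ in $B$ as $N\to\infty$, for every $i$.

The ring homomorphism
\[
\cA\longrightarrow B[\epsilon]/(\epsilon^{k+1}),\qquad \phi\longmapsto\sum_{i\le k}\epsilon^i\,\Xi^i\phi/i!
\]
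has kernel $\cI_k$. It is finite, since the target is filtered by copies of $B$. By the Artin--Rees lemma, $\varphi_N\to0$ in $\cA/\cI_k$. By \eqref{approx}, $\varphi$ lies in the closure of $\cI_k+(s)$. Ideals are closed by Krull's theorem, so the lemma follows.
\end{proof}

\begin{prop}\label{curves}
$Z$ is Hodge at every $s\in\tS$.
\end{prop}

\begin{proof}
Fix a diameter $s=\tau c$ of the disc, where $|c|=1$ and $-1<\tau<1$. Consider the functions
\begin{equation}\label{defect}
\tau\longmapsto\varphi\bigl(a_{\tau c}(\lambda)\bigr),
\end{equation}
where $a\in Z^\circ$, $\lambda\in\Cx$, and $\varphi$ is a holomorphic function on $M$ vanishing on $Z$. They are real analytic in $(\tau,a)$, holomorphic in $\lambda$, and zero at $\tau=0$. It suffices to show that they vanish identically. Then $Z$ is stable under every circle, by density of $Z^\circ$, and Lemma~\ref{tw} applies.

Suppose not, and let $k\ge1$ be the least order of vanishing at $\tau=0$ among them. The coefficient of $\tau^k$ is then $d\varphi(\delta_a(\lambda))$, for a normal vector $\delta_a(\lambda)$ to $Z$ at the regular point $a_o(\lambda)$. Thus $\delta_a$ is a holomorphic section, over $\Cx$, of the normal bundle $\mathcal N_a$ of $\cZ\subset\cM_o$ along $\ell_{a,o}$. Since $Z^\circ$ is connected, $\delta_a\not\equiv0$ for $a$ in a dense open subset of $Z^\circ$.

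By Lemma~\ref{extend} there are $\varphi_1,\dots,\varphi_e\in\cI_k$ whose restrictions to $\cM_o$ generate the ideal of $\cY$. Fix a neighborhood of $x$ on which this property and the conditions defining $\cI_k$ hold.

The set $\cY\cap\{\lambda=0\}$ has dimension $d$, so it contains points $\ell_{a,o}(0)$ with $a\in Z^\circ$ arbitrarily close to $x$. At such a point $\cZ$ is smooth, hence locally equal to $\cY$. We may therefore choose $a$ with $\delta_a\not\equiv0$ and with $\ell_{a,o}(0)$ a point of $\cY$ in our neighborhood. The $d\varphi_i$ then span the dual of $\mathcal N_a$ near $\lambda=0$.

For small $\lambda\ne0$, the conditions $\varphi_i\in\cI_k$ say that the Taylor coefficients of $\varphi_i$ in $s$, up to order $k$, vanish on $Z\times\Cx$ near $\ell_{a,o}(\lambda)$. Hence
\[
\varphi_i\bigl(\ell_{a,\tau c}(\lambda)\bigr)=\tau^k\,d\varphi_i(\delta_a(\lambda))+O(\tau^{k+1}).
\]
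The left side is smooth in $\tau$ and holomorphic in $\lambda$ across $\lambda=0$. So $\delta_a$ extends holomorphically to $\lambda=0$.

The real structure of (H3) preserves $Z\times\Cx$ and every $\ell_{a,s}$. So $\delta_a$ is real, and it also extends to $\lambda=\infty$. The twistor space of $Z^\circ$ is a submanifold of that of $M^{\irr}$. In both, the twistor lines have normal bundles which are sums of copies of $\cO(1)$. Hence $\mathcal N_a$ is also such a sum on $\mathbb P^1$.

But $a_s(1)=a$ and $a_s(-1)=\sigma a$ lie in $Z$ for every $s$. So $\delta_a$ vanishes at both $\lambda=1$ and $\lambda=-1$. It is therefore zero, a contradiction.
\end{proof}

\subsection{A reduction: the general case}\label{s:red}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (1) and fix $s\in\tS$, with image $\bar s\ne o$ in $S$. By Lemma~\ref{comp} and a faithful representation of $G$, we may assume that $Z$ is irreducible and $G=\mathrm{GL}_n$. Replacing $X$ by $X\times\mathbb P^2$, we may assume that the fibers have dimension at least two.

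Embed $X$ in $\mathbb P^m\times S$. Choose hypersurfaces of large degree which cut out smooth curves of genus at least two on both $X_o$ and $X_{\bar s}$. Choose an irreducible curve in $S$ through $o$ and $\bar s$. Its normalization has a hyperbolic Zariski open subset $S'$, containing points $o'$ and $s'$ above $o$ and $\bar s$, over which the hypersurfaces cut out a smooth family of curves $X'\to S'$.

Lift $S'\to S$ to the universal covers in such a way that a point above $s'$ maps to $s$. All the points above $o'$ map into $\Gamma o$. By the Lefschetz theorem, restriction to $X'$ is a closed embedding of character varieties. It commutes with parallel transport. It also commutes with the $\Cx$-actions, since harmonic bundles restrict to harmonic bundles.

So the image of $Z$ satisfies (1) for $X'/S'$, and so does a Levi lift of that image. By Proposition~\ref{curves} the lift is Hodge everywhere. Hence $Z$ is Hodge at $s$.
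\end{proof}

\begin{proof}[Proof of Corollaries~\ref{finite} and~\ref{maps}]
For the first, take the given point as base point and pass to the finite \'etale cover of $S$ defined by the stabilizer of $Z$. Then (1) holds.

For the second, the product $M_B(X_o,G)\times M_B(X'_o,G')$ is a closed subvariety of $M_B(X_o\times X_o',G\times G')$, compatibly with all the actions. Apply Corollary~\ref{finite} to the graph of $\Phi$ and the family $X\times_SX'$.
\end{proof}

\appendix
\section{Critical points along arcs}

The following lemma combines Kempf--Ness theory \cite{KN} with an induction on stabilizers, as in Kirwan's partial desingularization \cite{Ki}.

\begin{lem}\label{arc}
Let $A$ be a connected complex reductive group acting linearly on $H$, and let $A_0$ be a maximal compact subgroup. Let $k(x,t)$ be a real valued, $A_0$-invariant, real analytic function near $0\in H\times\C$. Assume that its Levi form in $x$ is positive definite at the origin. Let $x(t)$ be a holomorphic arc with $x(0)=0$.

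After a substitution $t\mapsto t^e$, there are a holomorphic arc $x'(t)\in\overline{Ax(t)}$ with $x'(0)=0$, and a real analytic germ $a(t)\in A$, such that $a(t)x'(t)$ is a critical point of $k(\cdot,t)$ on its $A$-orbit.
\end{lem}

\begin{proof}
We use induction on $\dim A$, and give $H$ the norm defined by the Levi form. Substituting the $H^A$-component of $x(t)$ into $k$, we may assume that $H^A=0$. If the image of $x(t)$ in $H\git A$ is constant, take $x'=0$. This covers the case of trivial $A$.

Otherwise, after base change, there is $m>0$ such that the image of $t^{-m}x(t)$ in $H\git A$ has a nonzero limit at $t=0$. Let $y_0$ be a vector of minimal length over this limit. Its orbit is the closed orbit in the fiber. The quotient map sends closed invariant sets to closed sets, so $(y_0,0)$ lies in the closure of $\{(y,t):t\ne0,\ y\in At^{-m}x(t)\}$. By curve selection and a further base change, we may assume that $x(t)=t^my(t)$, with $y$ holomorphic and $y(0)=y_0$.

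The part of the Taylor series of $k$ which is holomorphic or antiholomorphic in $x$ is $A$-invariant, so we may discard it. Then
\[
k(t^my,t)=|t|^{2m}k_1(y,t),
\]
where $k_1$ is real analytic near $(y_0,0)$ and $k_1(y,0)=|y|^2$.

The stabilizer $A_1$ of $y_0$ is the complexification of $A_1\cap A_0$, and $\dim A_1<\dim A$. The subspace $H_1=(\fa y_0)^\perp$ is $A_1$-stable and contains $y_0$. Multiplying $y(t)$ by a holomorphic arc in $A$, we may write $y(t)=y_0+x_1(t)$, with $x_1(t)\in H_1$ and $x_1(0)=0$.

Let $\mathfrak n$ be an $(A_1\cap A_0)$-stable complement of $i(\fa_1\cap\fa_0)$ in $i\fa_0$. On $\mathfrak n$ the function $|e^\zeta y_0|^2$ has a nondegenerate minimum at $0$. So the function $\zeta\mapsto k_1(e^\zeta(y_0+x_1),t)$ has a unique small critical point $\zeta(x_1,t)$, which is real analytic. Let $k_2(x_1,t)$ be the critical value. It is invariant under $A_1\cap A_0$. Since $H_1\perp\fa y_0$, we have $\zeta(x_1,0)=O(|x_1|^2)$. Therefore
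\[
k_2(x_1,0)=|y_0+x_1|^2+O(|x_1|^3),
\]
and the Levi form of $k_2$ is positive definite.

Apply the induction hypothesis to $k_2$, $x_1(t)$ and the identity component of $A_1$. It gives $x_1'(t)$ and $a_1(t)$. Put
\[
x'(t)=t^m\bigl(y_0+x_1'(t)\bigr),\qquad a(t)=e^{\zeta(a_1x_1',\,t)}\,a_1(t).
\]
At $a(t)x'(t)$ the function $k$ is stationary in the directions given by $\fa_0$, by varying $\zeta$, and by $\operatorname{Ad}(e^\zeta)\fa_1$. For small $t$ these directions span $\fa$.
\end{proof}

\end{document}
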